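\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Front of a Critical Branching Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe, at the scale of single particles, a critical driftless branching random walk on the integers conditioned to survive for $n$ generations. We prove that the configuration seen from the rightmost particle converges in law to an infinite point process, which is independent of the position of that particle and invariant under the dynamics. We determine the centering of the rightmost particle to within $o(1)$. It contains a logarithmic correction, universal up to the variance and skewness of the steps, and so does the tail of the all-time maximum. Finally, we prove that the occupied sites form on the order of $n^{1-\lambda_0}$ separate intervals, where $\lambda_0\in(1/2,1)$ is a universal eigenvalue, and that their rescaled number converges in law to the boundary local time of super-Brownian motion.
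\end{abstract}

\maketitle

\section{Introduction}

The front of a supercritical branching Brownian motion is understood down to individual particles. Bramson \cite{bramson} located the rightmost particle to within $O(1)$, and found a logarithmic correction to its linear motion. Lalley and Sellke \cite{lalley-sellke} conjectured that the particles near the front settle into an equilibrium. Convergence of the process seen from its tip was proved in \cite{abbs} and \cite{abk}; see also \cite{brunet-derrida}. The corresponding theorems for branching random walks are due to A\"id\'ekon \cite{aidekon} and Madaule \cite{madaule}.

For \emph{critical} branching the known results are much coarser. Let $M_n$ be the position of the rightmost particle of generation $n$, and let $M=\max_nM_n$. Following Sawyer and Fleischman \cite{sawyer} and Kesten \cite{kesten}, Lalley and Shao \cite{ls} proved that
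\begin{equation}\label{eq:ls}
P\{M\ge x\}\sim\frac{6\eta^2}{\sigma^2x^2}
\end{equation}
when the offspring law has mean $1$, variance $\sigma^2>0$ and three moments, and the steps have mean $0$, variance $\eta^2>0$ and more than four moments. They also proved that $M_n/\sqrt n$ has a limit law, conditional on survival. These theorems have since been extended to more general reproduction laws and to higher dimensions \cite{hjrs,lehericy,hou-zhu,aurillard}. The extensions again concern the leading order, which is dictated by a superprocess. A superprocess does not register $o(n)$ particles or displacements of size $o(\sqrt n)$, so it cannot tell us, for example, whether the distance between the two leading particles is tight. Ramola, Majumdar and Schehr \cite{rms} studied such distances for critical branching Brownian motion conditioned to have a fixed finite number of particles, whereas a surviving population typically has order $n$ of them.

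The purpose of this paper is to prove the critical counterparts of the supercritical theorems, and to exhibit a further feature of critical branching: the population has many interior fronts, whose number is governed by a nontrivial exponent.

We use the model of \cite{ls}. In every generation each particle, independently of the others,
\begin{enumerate}
\item[(A)] makes a jump with law $a=\{a_x\}_{x\in\Z}$, and then
\item[(B)] is replaced by a random number of offspring with law $\{p_k\}_{k\ge0}$.
\end{enumerate}
Throughout, the offspring law has mean $1$, variance $\sigma^2>0$ and finite third moment. The step law has mean $0$, variance $\eta^2>0$ and finite fourth moment. Since our statements are local, we also assume that it is not supported by a coset of a proper subgroup of $\Z$. Its skewness is $\kappa=\eta^{-3}\sum x^3a_x$. Unless otherwise stated there is one initial particle, at $0$. Generation $n$ has $N_n$ particles, at positions $X_{n,i}$, and $Z_n(x)$ of them are at $x$. We set $M_n=-\infty$ if $N_n=0$.

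Let $Y_t$ be super-Brownian motion with log-Laplace equation $\partial_tv=\frac12v''-\frac12v^2$, under its canonical measure $\N$ at the origin, so that $\N(Y_t\ne0)=2/t$. Write $Y_t(\xi)$ for its continuous density. The conditional Dawson--Watanabe theorem (see \cite{perkins}, Sec.~II.7) states that, given $N_{[nt]}>0$,
\begin{equation}\label{eq:dw}
\frac1{\sigma^2n}\sum_i\delta_{X_{[nt],i}/(\eta\sqrt n)}\Longrightarrow Y_t\quad\text{under }\N(\,\cdot\mid Y_t\neq0).
\end{equation}
Two profiles will appear:
\[
G(\xi)=\N\big(Y_1[\xi,\infty)>0\mid Y_1\ne0\big),\qquad F(\xi)=\N\big(Y_1(\xi)>0\mid Y_1\ne0\big).
\]
Our first theorem is the analogue of Bramson's.

\begin{thm}\label{thm:position}
There are a universal Schwartz function $H$ and a constant $c$, depending on the branching random walk, such that uniformly in $x\in\Z$,
\[
P\{M_n\ge x\mid N_n>0\}=G(\xi)+\frac{\kappa H(\xi)+o(1)}{\sqrt n},\qquad \xi=\frac{x-\beta\eta\kappa\log n-c}{\eta\sqrt n},
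\]
where
\begin{equation}\label{eq:beta}
\beta=\frac{\int \xi\,|G'(\xi)|^3e^{\xi^2/2}\,d\xi}{3\int G'(\xi)^2e^{\xi^2/2}\,d\xi}>0 .
\end{equation}
In particular, uniformly in $x\in\Z$,
\begin{equation}\label{eq:llt}
\eta\sqrt n\,P\{M_n=x\mid N_n>0\}=\big|G'(x/(\eta\sqrt n))\big|+o(1).
\end{equation}
Moreover, for some constant $c'$,
\begin{equation}\label{eq:mean}
E(M_n\mid N_n>0)=\eta\sqrt n\int\xi|G'(\xi)|\,d\xi+\beta\eta\kappa\log n+c'+o(1).
\end{equation}
\end{thm}

For the all-time maximum the coefficient of the logarithm is explicit.

\begin{thm}\label{thm:alltime}
If the step law has finite sixth moment, then for some constant $c$, as $x\to\infty$ through the integers,
\[
P\{M\ge x\}=\frac{6\eta^2}{\sigma^2}\Big(x-\frac47\eta\kappa\log x-c+o(1)\Big)^{-2}.
\]
In particular, $P\{M=x\}\sim12\eta^2/(\sigma^2x^3)$.
\end{thm}

Our main result concerns the configuration $Z_n^*=(Z_n(M_n-k))_{k\ge0}$ seen from the tip. Convergence in law refers to the product topology.

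\begin{thm}\label{thm:tip}
There is a random sequence $Z^*=(Z^*(k))_{k\ge0}$ of nonnegative integers with the following properties.
\begin{enumerate}
\item[(a)] For any integers $x_n=O(\sqrt n)$, the law of $Z_n^*$ given $M_n=x_n$ converges to that of $Z^*$. Hence, given $N_n>0$, the pair $(M_n/\sqrt n,Z_n^*)$ converges in law to a pair with independent components.
\item[(b)] The law of $Z_n^*$ given $N_n>0$ has the same limit for every sequence of nonempty initial configurations with $O(n)$ particles.
\item[(c)] Almost surely $\sum_kZ^*(k)=\infty$. If $Z^*(k)$ particles are placed at $-k$ for each $k\geq 0$ and run for one generation, then the new generation has a rightmost particle, and seen from that particle it has the law of $Z^*$.
\item[(d)] For a universal constant $\Theta>0$, we have $E\sum_{k\le r}Z^*(k)\sim\Theta\sigma^2r^2/\eta^2$ as $r\to\infty$.
\end{enumerate}
\end{thm}

A typical occupied site holds order $\sqrt n$ particles, but the tip is not the only place where the population thins out. Call a maximal interval of occupied sites an \emph{island}, and let $I_n$ be the number of islands in generation $n$. Let $-\lambda_0$ be the top eigenvalue of $\frac12\partial^2-\frac12\xi\partial-2F$ on $L^2(e^{-\xi^2/2}d\xi)$, with positive normalized eigenfunction $\varphi_0$, and put $\psi_0=\varphi_0e^{-\xi^2/2}$. This eigenvalue was introduced by Mueller, Mytnik and Perkins \cite{mmp}, who showed that $1/2<\lambda_0<1$. Numerically $\lambda_0\approx0.888$ \cite{hughes-perkins}. Hughes \cite{hughes} proved that
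\[
L=\lim_{\theta\to\infty}\theta^{2\lambda_0}\int Y_1(\xi)e^{-\theta Y_1(\xi)}\,d\xi
\]
exists in $L^2(\N)$; it is the total mass of the \emph{boundary local time}. By \cite{hughes-perkins}, $L>0$ almost everywhere on $\{Y_1\ne0\}$.

\begin{thm}\label{thm:islands}
\textup{(a)} For each $j\ge1$ there is $\gamma_j\ge0$ such that, uniformly in $x\in\Z$,
\[
P\{Z_n(x)=j\}=n^{-1/2-\lambda_0}\big(\gamma_j\,\psi_0(x/(\eta\sqrt n))+o(1)\big).
\]
Here $\gamma_j>0$ unless the left side vanishes for all $n\ge1$ and all $x$.

\textup{(b)} There is $\gamma>0$ such that the law of $I_n/n^{1-\lambda_0}$ given $N_n>0$ converges to the law of $\gamma L$ under $\N(\,\cdot\mid Y_1\ne0)$.
\end{thm}

The proofs start from the nonlinear convolution equation and the Feynman--Kac point of view of \cite{ls}. The probability of a microscopic event is a \emph{difference} of two solutions of that equation, as in \cite{brunet-derrida,abk}. Here the difference is polynomially smaller than either solution, so the scaling limit does not determine it. It solves a linear equation, however, and Proposition~\ref{prop:linear} gives exact asymptotics for such equations. The killed Ornstein--Uhlenbeck operator that governs them is taken from \cite{mmp}. Similar uses of self-similar variables for partial differential equations can be found in \cite{bk,nrr}. The logarithm in Theorem~\ref{thm:position} arises because the error due to skewness decays at exactly the same rate as the effect of translating the front.

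\section{Feynman--Kac Asymptotics}

\subsection{The convolution equation and its linearization}

Let $Q(s)=1-\sum_kp_k(1-s)^k$. This function is increasing, concave and $C^3$ on $[0,1]$. It satisfies $Q'(s)=1-\sigma^2s+O(s^2)$, $|Q''|\le\sigma^2$, and $Q'>0$ on $[0,1)$. For $h:\Z\to[0,1]$ define
\[
u_n[h](x)=1-E\prod_i\big(1-h(x-X_{n,i})\big).
\]
Thus $u_n[\one_{(-\infty,0]}](x)=P\{M_n\ge x\}$. Conditioning on the first generation gives
\begin{equation}\label{eq:conv}
u_0=h,\qquad u_{n+1}=a*Q(u_n).
\end{equation}
The solution increases with $h$. For $n\geq 1$ it is at most $P\{N_n>0\}\le\min(1-p_0,C/n)$, and $p_0>0$.

Let $S_n$ be a random walk with step law $a$. Given functions $V_n:\Z\to[0,1]$, called a \emph{killing sequence}, set $K_{n,n+1}w=a*((1-V_n)w)$, and let $K_{m,n}$ be the composition of these operators from time $m$ to time $n$. Then
\begin{equation}\label{eq:fk}
K_{m,n}\delta_y(x)=E\Big(\prod_{j=m}^{n-1}(1-V_j(S_j));\,S_n=x\;\Big|\;S_m=y\Big).
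\end{equation}
For $u,\tilde u\in[0,1]$ we have $Q(\tilde u)-Q(u)=(1-V[u,\tilde u])(\tilde u-u)$, where
\begin{equation}\label{eq:V}
V[u,\tilde u]=1-\int_0^1Q'(u+t(\tilde u-u))\,dt=\frac{\sigma^2}2(u+\tilde u)+O(u^2+\tilde u^2).
\end{equation}
Consequently
\begin{equation}\label{eq:diff}
u_n[\tilde h]-u_n[h]=K_{0,n}(\tilde h-h)\quad\text{with}\quad V_n=V[u_n[h],u_n[\tilde h]].
\end{equation}
When $\tilde h=h$, so that $1-V_n=Q'(u_n[h])$, we write $K^h_{m,n}$. This is the derivative of the map $u_m\mapsto u_n$, so for bounded $g$,
\begin{equation}\label{eq:deriv}
K^h_{m,n}g(x)=E\sum_ig(x-X_{n-m,i})\prod_{l\ne i}\big(1-u_m[h](x-X_{n-m,l})\big).
\end{equation}

\subsection{Killed Ornstein--Uhlenbeck processes}

For a bounded smooth $V\ge0$, the operator $A_V=\frac12\partial^2-\frac12\xi\partial-V$ is self-adjoint on $L^2(e^{-\xi^2/2}d\xi)$ and has compact resolvent. Its top eigenvalue $-\lambda=-\lambda(V)$ is simple, and is the only one with a positive eigenfunction $\varphi$ (see \cite{mmp}, Sec.~2). By the variational formula, $\lambda(V)$ is strictly increasing in $V$. Put $\psi=\varphi e^{-\xi^2/2}$, normalized so that $\int\varphi\psi=1$.

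Let $O_t$ be the diffusion with generator $A_0$, and let $\Gamma_t(y,z)$ be its Lebesgue transition density when it is killed at rate $V$. Set
\[
\omega(\xi)=(1+\xi^2)^{3/2},\qquad\|g\|=\int\omega|g|+\sup|g|.
\]
Since $\Gamma_1$ is dominated by the unkilled Gaussian kernel, the spectral gap and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:gap}
\int\omega(z)\,|e^{\lambda t}\Gamma_t(y,z)-\varphi(y)\psi(z)|\,dz\to0\quad\text{as }t\to\infty,
\end{equation}
locally uniformly in $y$.

\begin{lem}\label{lem:profiles}
Let $\Phi$ be $F$ or $G$. Then $0<\Phi<1$, the function $e^{\xi^2/4}\Phi'$ is a Schwartz function, and
\begin{equation}\label{eq:ode}
\tfrac12\Phi''+\tfrac12\xi\Phi'+\Phi(1-\Phi)=0.
\end{equation}
Moreover $\lambda(\Phi)\ge\frac12$, $\lambda(2G)=1$, and $\frac12<\lambda(2F)=\lambda_0<1$. For $V=2G$ the function $\psi$ is a positive multiple of $-G'$.
\end{lem}

\begin{proof}
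The function $2t^{-1}\Phi(x/\sqrt t)$ is the increasing limit, as $\theta\to\infty$, of the solutions of the log-Laplace equation with initial data $\theta\delta_0$ or $\theta\one_{(-\infty,0]}$. These are bounded by $2/t$, so the limit is a smooth solution. This gives \eqref{eq:ode}. By \cite{dip}, Theorem~3.3, $G(\xi)\le Ce^{-\xi^2/3}$ for $\xi\ge0$. Also $1-G(\xi)\le G(-\xi)$ and $F(\xi)\le G(|\xi|)$, so $\Phi(1-\Phi)\le Ce^{-\xi^2/3}$. Since $\Phi$ is nonconstant, uniqueness for \eqref{eq:ode} gives $0<\Phi<1$. Integrating
\begin{equation}\label{eq:ode2}
(e^{\xi^2/2}\Phi')'=-2e^{\xi^2/2}\Phi(1-\Phi)
\end{equation}
gives $\Phi'=O(e^{-\xi^2/3})$. By \eqref{eq:ode}, the higher derivatives obey the same bound up to polynomial factors.

Equation \eqref{eq:ode} and its derivative can be written as
\[
A_\Phi(e^{\xi^2/2}\Phi)=-\tfrac12e^{\xi^2/2}\Phi,\qquad A_{2\Phi}(e^{\xi^2/2}\Phi')=-e^{\xi^2/2}\Phi'.
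\]
Since a nonnegative local martingale is a supermartingale, the first identity gives $\int_{-1}^1\Gamma_t(0,z)\,dz\le Ce^{-t/2}$ for $V=\Phi$. Hence $\lambda(\Phi)\ge\frac12$ by \eqref{eq:gap}, and $\lambda(2\Phi)>\frac12$. The second identity exhibits a square-integrable eigenfunction with eigenvalue $-1$. For $\Phi=G$ it has constant sign, so it is the top eigenfunction. For $\Phi=F$ it changes sign, so it is not.
\end{proof}

Call $V\ge0$ \emph{admissible} if $V'$ is a Schwartz function and $\lambda(V)\le1$.

\begin{lem}\label{lem:ou}
If $V$ is admissible, then as $|\xi|\to\infty$,
\[
\varphi=O(|\xi|^{5/2}),\qquad \varphi',\varphi'''=O(|\xi|^{3/2}),\qquad \varphi''=O(|\xi|^{1/2}).
\]
Furthermore, $\sup_y\omega(y)^{-1}\|e^{\lambda t}\Gamma_t(y,\cdot)-\varphi(y)\psi\|\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
Outside some compact interval, $A_0g\le-\frac98g$ for both $g=\omega$ and $g=\omega^{5/6}$. If $\tau$ is the hitting time of this interval, it follows that
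\[
E^y(\omega(O_t);\tau>t)\le e^{-9t/8}\omega(y),\qquad E^ye^{\lambda\tau}\le\omega(y)^{5/6}.
\]
The strong Markov property and \eqref{eq:gap} then give
\[
e^{\lambda t}\int\Gamma_t(y,z)\omega(z)\,dz\le e^{-t/8}\omega(y)+C\omega(y)^{5/6}.
\]
Letting $t\to\infty$ shows that $\varphi\le C\omega^{5/6}$. These two bounds for large $|y|$, and \eqref{eq:gap} for bounded $y$, prove the convergence for the integral part of the norm. The supremum part follows by applying the bounded kernel $\Gamma_1$ once more.

Finally, if $g$ has polynomial growth and $g''-\xi g'=O(|\xi|^b)$, then integrating $(g'e^{-\xi^2/2})'$ from $\pm\infty$ gives $g'=O(|\xi|^{b-1})$. Apply this to $\varphi''-\xi\varphi'=2(V-\lambda)\varphi$, and then to the derivative of this equation. This bounds $\varphi'$ and $\varphi''$, and the differentiated equation bounds $\varphi'''$.
\end{proof}

\subsection{The discrete operators}

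For a function $g$ on $\mathbb R$ write $g^{(n)}(x)=g(x/(\eta\sqrt n))$. For $w:\Z\to\mathbb R$ and $n\geq 1$ set
\[
\langle w,g\rangle_n=\frac1{\eta\sqrt n}\sum_xw(x)g^{(n)}(x),\qquad|w|_n=\langle|w|,\omega\rangle_n,\qquad\|w\|_n=|w|_n+\sup|w|.
\]
Since $|K_{m,n}w|\le a^{*(n-m)}*|w|$, for every killing sequence and all $1\le m\le n$,
\begin{equation}\label{eq:trivial}
|K_{m,n}w|_n\le C|w|_m,\qquad\|K_{m,n}w\|_n\le C\|w\|_m.
\end{equation}
In this subsection $V$ is admissible and $\alpha=\lambda(V)+\frac12$.

\begin{lem}\label{lem:block}
Suppose that $\sup|nV_n-V^{(n)}|\le\eps_n\to0$. For each $\eps>0$ and each sufficiently large integer $R$ there is $n_0$ such that, for $n\ge n_0$ and $m=[n/R]$,
\[
\big\|n^\alpha K_{m,n}w-m^\alpha\langle w,\varphi\rangle_m\psi^{(n)}\big\|_n\le\eps\, m^\alpha|w|_m
\]
whenever $|w|_m<\infty$. The thresholds depend on the killing sequence only through $(\eps_n)$.
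\end{lem}

\begin{proof}
By linearity it suffices to take $w=\delta_y$. With $y'=y/(\eta\sqrt m)$, we must show that
\[
\big\|(n/m)^\lambda\eta\sqrt n\,K_{m,n}\delta_y-\varphi(y')\psi^{(n)}\big\|_n\le\eps\,\omega(y').
\]
Suppose first that $|y'|\ge\sqrt R$. Ignoring the killing, the first term has norm at most $CR^{\lambda}\omega(y'/\sqrt R)\le CR^{-1/2}\omega(y')$. The second has norm at most $CR^{-1/4}\omega(y')$. This suffices for large $R$.

For the remaining $y$, by Lemma~\ref{lem:ou} and compactness it is enough to prove that for fixed $R$, if $n\to\infty$ and $y'\to y_0$, then
\begin{equation}\label{eq:kernel}
\big\|\eta\sqrt n\,K_{m,n}\delta_y-\Gamma_{\log R}(y_0,\cdot)^{(n)}\big\|_n\to0.
\end{equation}
Let $B$ be Brownian motion with $B_1=y_0$. Then $O_s=e^{-s/2}B_{e^s}$, and killing $O$ at rate $V$ amounts to killing $B$ at rate $t^{-1}V(B_t/\sqrt t)$. Fix $\theta<1$ close to $1$. Suppress the killing in \eqref{eq:fk} after time $\theta n$, and the killing of $B$ after time $\theta R$. This changes both kernels pointwise by factors in $[1,\theta^{-C}]$. The modified kernels converge locally uniformly, by Donsker's theorem up to time $\theta n$ and the local central limit theorem afterwards. Letting $\theta\to1$ gives locally uniform convergence in \eqref{eq:kernel}. The tails are negligible in both parts of the norm, by domination by $a^{*(n-m)}$, the local central limit theorem, and the fourth moment bound. The argument is unchanged if the killing sequence varies with $n$ subject to the hypothesis, which gives the stated uniformity.
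\end{proof}

\begin{prop}\label{prop:linear}
Let $m\ge1$, $\|w_m\|_m<\infty$, and $w_n=K_{m,n}w_m$. The constants below do not depend on $m$ or $w_m$.
\begin{enumerate}
\item[(a)] If $nV_n\ge V^{(n)}-o(1)$ uniformly, then for every $\eps>0$,
\[
\|w_n\|_n\le C(m/n)^{\alpha-\eps}\|w_m\|_m,\qquad|w_n|_n\le C(m/n)^{\alpha-\eps}|w_m|_m.
\]
\item[(b)] If $\sup|nV_n-V^{(n)}|\le C_1n^{-\delta}$ with $0<\delta\le\frac12$, then $c_n=n^\alpha\langle w_n,\varphi\rangle_n$ has a limit $c_\infty$, and
\begin{gather}
|c_\infty-c_n|\le Cn^{\alpha-\delta}|w_n|_n,\label{eq:rate}\\
\|w_n\|_n\le C(m/n)^\alpha\|w_m\|_m,\label{eq:bound}\\
\|n^\alpha w_n-c_\infty\psi^{(n)}\|_n\to0.\label{eq:limit}
\end{gather}
Here $C$ depends on the killing sequence only through $C_1$ and $\delta$.
\item[(c)] If in addition $w_m\ge0$, $w_m\not\equiv0$, and $V_n<1$ for $n\ge m$, then $c_\infty>0$.
\end{enumerate}
\end{prop}

\begin{proof}
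(a) Replacing $w_m$ by $|w_m|$ and $V_n$ by $\min(V_n,V^{(n)}/n)$, we may assume the hypothesis of Lemma~\ref{lem:block}. Between times $[n/R]$ and $n$, the quantity $j^\alpha\|w_j\|_j$ then grows by at most a factor $C_0$ independent of $R$, and so does $j^\alpha|w_j|_j$. Choose $R$ with $C_0\le R^\eps$, iterate downward from $n$, and use \eqref{eq:trivial} for the remaining time interval.

(b) If $\Delta$ has law $a$, then $\eta(c_{n+1}-c_n)$ equals
\[
\sum_xw_n(x)\Big\{(1-V_n(x))(n+1)^\lambda E\varphi^{(n+1)}(x+\Delta)-n^\lambda\varphi^{(n)}(x)\Big\}.
\]
By Lemma~\ref{lem:ou}, the second-order Taylor remainder of $\varphi(\xi+y)$ is at most $C\omega(\xi)|y|^3$ for all $y$; for $|y|>1$, bound each term separately. Also, the second $t$-derivative of $t^\lambda\varphi(x/(\eta\sqrt t))$ is $O(t^{\lambda-2}\omega^{(t)}(x))$. So the expression in braces is
\[
n^{\lambda-1}(A_V\varphi+\lambda\varphi)^{(n)}(x)+O\big(n^{\lambda-1-\delta}\omega^{(n)}(x)\big),
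\]
and its first term vanishes. Hence $|c_{n+1}-c_n|\le Cn^{\alpha-1-\delta}|w_n|_n$. Summing, with the help of (a) for $\eps=\delta/2$, proves convergence and \eqref{eq:rate}. It also gives $\sup_{n\geq m}|c_n|\le Cm^\alpha|w_m|_m$.

Put $b_n=n^\alpha\|w_n\|_n$. For suitable $R$, Lemma~\ref{lem:block} gives $b_n\le C|c_{[n/R]}|+\frac12b_{[n/R]}$ when $n\ge\max(n_0,Rm)$. Together with \eqref{eq:trivial} this yields \eqref{eq:bound}. Applying Lemma~\ref{lem:block} again, with arbitrary $\eps$, shows that the upper limit in \eqref{eq:limit} is at most $\eps\sup_nb_n$.

(c) For large $j$ we have $w_j(0)>0$, by \eqref{eq:fk} and the local central limit theorem. By \eqref{eq:rate}, the solution started from $\delta_0$ at time $j$ has limit coefficient at least $\eta^{-1}j^\lambda(\varphi(0)-Cj^{-\delta})$, which is positive for large $j$.
\end{proof}

\section{Position of the Front: Proofs of Theorems \ref{thm:position} and \ref{thm:alltime}}

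\subsection{Scaling limits with a rate}

We consider two types of initial data $h:\Z\to[0,1]$. \emph{Front data} equal a constant $\theta>0$ near $-\infty$ and vanish near $+\infty$; for these put $\Phi=G$. \emph{Local data} are finitely supported and not identically zero; for these put $\Phi=F$ and $\theta=1$. Let $q_0=\theta$ and $q_{n+1}=Q(q_n)$, so that $q_n=P\{N_n>0\}$ when $\theta=1$. Since $1/q_{n+1}-1/q_n=\sigma^2/2+O(q_n)$,
\begin{equation}\label{eq:q}
q_n=\frac2{\sigma^2n}\big(1+O(n^{-1}\log n)\big).
\end{equation}
We compare $u_n=u_n[h]$ with $U_n=q_n\Phi^{(n)}$. In this subsection and the next, additive error terms for functions on $\Z$ are measured in $\|\cdot\|_n$ unless otherwise stated.

\begin{lem}\label{lem:residual}
The residual $r_n=a*Q(U_n)-U_{n+1}$ satisfies
\[
r_n=-\frac{\kappa}{3\sigma^2}n^{-5/2}(\Phi''')^{(n)}+O(n^{-3}\log n).
\]
\end{lem}

\begin{proof}
Suppose that $g'$ is a Schwartz function. The third-order Taylor remainder of $g(\cdot-y)$, sampled on the lattice, has norm at most $Cy^4$. For $|y|>1$ this holds because the sampled translate $g'(\cdot-s)$ has norm $O(\omega(s))$. Hence
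\begin{equation}\label{eq:taylor}
a*g^{(n)}-g^{(n+1)}=\frac1{2n}(g''+\xi g')^{(n)}-\frac{\kappa}{6n^{3/2}}(g''')^{(n)}+O(n^{-2}).
\end{equation}
The error formula for linear interpolation gives $Q(qs)-sQ(q)=-\frac12Q''(\zeta)q^2s(1-s)$ for some $\zeta\in[0,q]$. With \eqref{eq:q} this yields
\[
Q(U_n)=q_{n+1}\big\{\Phi^{(n)}+n^{-1}(\Phi-\Phi^2)^{(n)}+O(n^{-2}\log n)\big\}.
\]
Now convolve with $a$, and use \eqref{eq:taylor} and \eqref{eq:ode}.
\end{proof}

The error $e_n=u_n-U_n$ satisfies
\begin{equation}\label{eq:error}
e_{n+1}=K_{n,n+1}e_n+r_n,\qquad V_n=V[u_n,U_n].
\end{equation}
Also $\|e_1\|_1<\infty$, because $\sum_x|x|^3P\{|\Delta|\ge|x|\}<\infty$.

\begin{prop}\label{prop:first}
For front data and for local data there is $\delta\in(0,\frac12)$ such that $\|e_n\|_n\le Cn^{-1-\delta}$.
\end{prop}

\begin{proof}
We begin with a crude lower bound. For some $y$ and all large $n$ we have $h\ge h'=n^{-1/2}\delta_y$. Since $Q(s)\le s$, we have $u_j[h']\le C(n(j+1))^{-1/2}$. Since $Q(s)\ge s(1-\sigma^2s/2)$, it follows that for $|x|\le\eta\sqrt n$,
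\[
u_n(x)\ge n^{-1/2}a^{*n}(x-y)\prod_{j<n}\Big(1-\frac C{\sqrt{n(j+1)}}\Big)\ge\frac cn.
\]
By \eqref{eq:V}, therefore, $nV_n\ge V^{(n)}-o(1)$ uniformly, where $V=\Phi+\chi$ for a small nonzero bump function $0\le\chi\le\Phi$. Lemma~\ref{lem:profiles} gives $\frac12<\lambda(V)\le1$. So Proposition~\ref{prop:linear}(a) applies with exponent $1+\delta$ for some $\delta\in(0,\frac12)$, and \eqref{eq:error} yields
\[
\|e_n\|_n\le C\sum_{m\le n}(m/n)^{1+\delta}m^{-5/2}\le Cn^{-1-\delta}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:use}
Proposition~\ref{prop:linear}\textup{(b)} applies, with $V=2\Phi$, to the killing sequence in \eqref{eq:error}. It also applies to the one in \eqref{eq:diff} whenever $h$ and $\tilde h$ have the same type. The constants are uniform when $h$ and $\tilde h$ lie between two fixed data of that type.

If, moreover, $h$ and $\tilde h$ vary only on a fixed finite set, and $w_0$ is supported there, then the coefficient $c_\infty$ of $K_{0,n}w_0$ is continuous in $(h,\tilde h,w_0)$.
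\end{cor}

\begin{proof}
The first assertions follow from Proposition~\ref{prop:first}, \eqref{eq:V} and monotonicity in $h$. Each $c_n$ is continuous by dominated convergence, and $c_n\to c_\infty$ uniformly by \eqref{eq:rate} and \eqref{eq:bound}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:position}}

Define
\[
\mathcal Lg=\tfrac12g''+\tfrac12\xi g'+(\tfrac32-2G)g=e^{-\xi^2/2}(A_{2G}+1)(e^{\xi^2/2}g).
\]
This operator is self-adjoint on $L^2(e^{\xi^2/2}d\xi)$, and its kernel is spanned by $G'$. By the Fredholm alternative, there is a unique $H$ orthogonal to $G'$ such that
\begin{equation}\label{eq:H}
\mathcal LH=\tfrac16G'''-\beta G',\qquad\text{where}\quad\beta=\frac{\int G'''G'e^{\xi^2/2}}{6\int G'^2e^{\xi^2/2}}.
\end{equation}
Conjugation by $e^{\xi^2/4}$ turns $2\mathcal L$ into $\partial^2-W$, where $W=\xi^2/4+4G-5/2$. This is a harmonic oscillator perturbed by a function with bounded derivatives of all orders. The conjugated right side of \eqref{eq:H} is a Schwartz function, and hence so are $e^{\xi^2/4}H$ and $H$.

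To verify \eqref{eq:beta}, let $\chi=e^{\xi^2/4}G'$, so that $\chi''=W\chi$. Multiplying by $\chi$ and by $\xi\chi'$ and integrating, we obtain
\[
\int\chi'^2=-\int W\chi^2=\int(W+\xi W')\chi^2 .
\]
Thus $2\int\chi'^2=\int\xi W'\chi^2$, and
\[
\int G'''G'e^{\xi^2/2}=\int\big(\tfrac14\xi^2\chi^2-\chi'^2\big)=-2\int\xi G'\chi^2=2\int\xi|G'|^3e^{\xi^2/2}.
\]
By \eqref{eq:ode2}, $|G'|e^{\xi^2/2}$ is strictly increasing. So $|G'(\xi)|>|G'(-\xi)|$ for $\xi>0$, and $\beta>0$.

Now let $h$ be any front data, and define the corrector
\[
D_n=\frac{2\kappa}{\sigma^2}n^{-3/2}\big(H-\beta(\log n)G'\big)^{(n)}.
\]
For a Schwartz function $g$, \eqref{eq:taylor} and Corollary~\ref{cor:use} give
\[
K_{n,n+1}(n^{-3/2}g^{(n)})-(n+1)^{-3/2}g^{(n+1)}=n^{-5/2}(\mathcal Lg)^{(n)}+O(n^{-5/2-\delta}).
\]
Since $\mathcal LG'=0$, it follows that
\[
K_{n,n+1}D_n-D_{n+1}=\frac{2\kappa}{\sigma^2}n^{-5/2}(\mathcal LH+\beta G')^{(n)}+O(n^{-5/2-\delta}\log n).
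\]
By \eqref{eq:H}, the main term cancels that of $r_n$. Therefore
\[
e_n-D_n=\sum_{m=1}^nK_{m,n}\rho_m,\qquad\text{with}\quad\sum_mm^{3/2}\|\rho_m\|_m<\infty.
\]
Here $\alpha=3/2$ and $\psi$ is a multiple of $G'$. Apply \eqref{eq:limit} to each term, using \eqref{eq:bound} for domination. We conclude that for some constant $c_h$,
\begin{equation}\label{eq:expansion}
\frac{u_n[h]}{q_n}=G^{(n)}+\frac1{\sqrt n}\big(\kappa H-(\beta\kappa\log n+c_h)G'\big)^{(n)}+o(n^{-1/2}).
\end{equation}

Take $h=\one_{(-\infty,0]}$. Taylor's formula turns \eqref{eq:expansion} into the first assertion of the theorem, and subtracting the values at $x$ and $x+1$ gives \eqref{eq:llt}. To obtain \eqref{eq:mean}, subtract $h$ from \eqref{eq:expansion} and sum over $x$. The error contributes $o(1)$, by the definition of the norm. If $T$ is a random variable with tail $G$, the leading term contributes $E\lfloor\eta\sqrt n\,T\rfloor=\eta\sqrt n\,ET-\frac12+o(1)$. The middle term contributes $\beta\eta\kappa\log n$ plus a convergent sequence. \qed

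\subsection{Proof of Theorem \ref{thm:alltime}}

The function $u(x)=P\{M\ge x\}$ equals $1$ for $x\le0$ and satisfies $u=a*Q(u)$ for $x\ge1$. Put
\[
f_s(x)=\max(x,1)^{-s},\quad A=6\eta^2/\sigma^2,\quad U=\min(1,Af_2),\quad V=V[u,U],
\]
and let $Kg=a*((1-V)g)$. By \eqref{eq:ls}, $V\sim6\eta^2f_2$ as $x\to\infty$. Recurrence and optional stopping give a maximum principle: if $g$ is bounded, $g\ge0$ on $(-\infty,\ell]$, and $g\ge Kg$ on $(\ell,\infty)$, then $g\ge0$.

Steps larger than $x/2$ have probability $O(x^{-6})$. For the other steps we use Taylor's formula. As $x\to\infty$, this gives
\begin{align*}
(I-K)(u-U)&=a*Q(U)-U=4\kappa\eta^3Af_5+O(f_6),\\
(I-K)f_s&=\eta^2\big(6-\tfrac12s(s+1)+o(1)\big)f_{s+2},\qquad2<s<4.
\end{align*}
The maximum principle with $s=11/4$ shows that $|u-U|\le Cf_{11/4}$. Hence $V=6\eta^2f_2+O(f_{11/4})$, and so
\[
(I-K)f_3=O(f_{23/4}),\qquad(I-K)(f_3\log_+)=\tfrac72\eta^2f_5+O(f_{11/2}),
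\]
where $\log_+x=\log\max(x,1)$. Consequently the function
\[
w=u-U-\tfrac87\eta\kappa Af_3\log_+
\]
satisfies $(I-K)w=O(f_{11/2})$. The theorem is equivalent to the convergence of $x^3w(x)$.

For large $\ell$, the function $b=(2\ell^{-1/2}f_3-f_{7/2})_+$ satisfies $(I-K)b\ge\eta^2f_{11/2}$ on $(\ell,\infty)$. Indeed, taking the positive part matters only below $\ell/4$, so it changes $Kb$ by $O(f_6)$. Comparison with $\eps f_3$ plus a multiple of $b$ now proves the following statement. If $g$ is bounded, $|g|\le\eps f_3$ on $(-\infty,\ell]$, and $|(I-K)g|\le C_1f_{11/2}$ on $(\ell,\infty)$, then
\begin{equation}\label{eq:barrier}
|g|\le\big(\eps+C(C_1+\eps)\ell^{-1/2}\big)f_3.
\end{equation}
With $\ell$ fixed, this gives $|w|\le Cf_3$.

Next we show that
\begin{equation}\label{eq:slow}
\max_{\ell-\sqrt\ell\le x\le\ell}|w(x)-w(\ell)|=o(\ell^{-3}).
\end{equation}
Iterate $w=Kw+O(f_{11/2})$ from $x$ for $j=[\ell^{3/2}]$ steps, stopping the walk if it enters $(-\infty,\ell/2]$. The accumulated error is $O(\ell^{-4})$. Stopping has probability $o(1)$, as does killing before that time. At the stopping point $|w|\le C\ell^{-3}$, unless some step exceeds $\ell/4$, which has probability $O(j\ell^{-6})=o(\ell^{-3})$. Therefore
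\[
w(x)=\sum_{y>\ell/2}a^{*j}(x-y)w(y)+o(\ell^{-3}).
\]
Since $\sqrt\ell=o(\sqrt j)$, the laws $a^{*j}(x-\cdot)$ and $a^{*j}(\ell-\cdot)$ differ by $o(1)$ in total variation. This proves \eqref{eq:slow}.

Finally, apply \eqref{eq:barrier} to $g=(w-\ell^3w(\ell)f_3)\one_{[\ell-\sqrt\ell,\infty)}$. By \eqref{eq:slow} we may take $\eps=o(1)$ as $\ell\to\infty$. For $x>\ell$, the truncation changes $Kg(x)$ by at most
\[
Cx^{-3}P\{\Delta>\sqrt x\}+CP\{\Delta>x/2\}=O(x^{-6}),
\]
so $C_1$ can be chosen independently of $\ell$. Thus $\sup_{x>\ell}|x^3w(x)-\ell^3w(\ell)|\to0$. \qed

\section{The View from the Tip: Proof of Theorem \ref{thm:tip}}

In this section $V=2G$ and $\alpha=3/2$. From now on $q_n=P\{N_n>0\}$.

\subsection{Convergence}

Fix $r\geq 0$ and $s=(s_0,\dots,s_r)\in[0,1]^{r+1}$. Let $h$ equal $1$ on the negative integers, $1-s_k$ at each $k\in[0,r]$, and $0$ beyond $r$. Let $\tilde h$ agree with $h$ except that $\tilde h(0)=1$. Then
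\[
w_n^s(x):=u_n[\tilde h](x)-u_n[h](x)=E\Big(\prod_{k\le r}s_k^{Z_n^*(k)};\,M_n=x\Big).
\]
Both data lie between $h^-=\one_{(-\infty,-1]}$ and $\one_{(-\infty,r]}$. By Corollary~\ref{cor:use},
\begin{equation}\label{eq:pgf}
\|n^{3/2}w_n^s-c(s)\psi^{(n)}\|_n\to0,
\end{equation}
where $c(s)$ is continuous on the closed cube. Also $c(\mathbf 1)>0$, by \eqref{eq:llt}. As $\psi$ is positive and continuous, the generating function of $(Z^*_n(k))_{k\le r}$ given $M_n=x_n$ converges to $c(s)/c(\mathbf 1)$. This limit does not depend on $(x_n)$. It is continuous at $\mathbf 1$, so it is the generating function of a probability law. These laws are consistent in $r$ and define $Z^*$. The asymptotic independence follows because $M_n/\sqrt n$ converges in law. This proves (a).

For (b), let the initial particles be at $y_1,\dots,y_N$, where $1\le N\le Cn$. By independence, the quantity $E(\prod_ks_k^{Z_n^*(k)};M_n=x)$ now equals
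\[
\sum_iw_n^s(x-y_i)\prod_{l<i}\big(1-u_n[\tilde h](x-y_l)\big)\prod_{l>i}\big(1-u_n[h](x-y_l)\big).
\]
By \eqref{eq:bound}, both $u_n[h]$ and $u_n[\tilde h]$ are uniformly within $O(n^{-3/2})$ of $u_n[h^-]$. Up to a factor $1+O(n^{-1/2})$, the coefficient of $w_n^s(x-y_i)$ is therefore $\prod_l(1-u_n[h^-](x-y_l))$, which does not depend on $s$. Summing over $x$ and using \eqref{eq:pgf}, we obtain
\[
E\Big(\prod_ks_k^{Z_n^*(k)};N_n>0\Big)=\frac{c(s)}{c(\mathbf 1)}P\{N_n>0\}+o(N/n).
\]
The survival probability here is $1-(1-q_n)^N\ge cN/n$, and (b) follows.

\subsection{The number of particles near the tip}

We return to one initial particle. Take $h=h^-+\theta\delta_r$, where $0\le\theta\le1$. By \eqref{eq:deriv},
\[
\sum_xK^h_{0,n}\delta_r(x)=E\Big(\sum_{k\le r}Z_n^*(k)(1-\theta)^{Z_n^*(k)-1};\,N_n>0\Big).
\]
At $\theta=0$, the bound \eqref{eq:bound} with $m=1$ gives
\begin{equation}\label{eq:cubic}
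E\Big(\sum_{k\le r}Z_n^*(k)\;\Big|\;N_n>0\Big)\le C(1+r)^3\qquad\text{for all }n,r.
\end{equation}
Divide the preceding identity by $q_n$ and let $n\to\infty$. For $\theta>0$ the integrand is bounded, so the limit is the corresponding expectation for $Z^*$. By Corollary~\ref{cor:use} the limit is continuous at $\theta=0$. Monotone convergence therefore gives
\[
E\sum_{k\le r}Z^*(k)=\frac{\sigma^2\eta}2\,c_\infty(r)\int\psi,
\]
where $c_\infty(r)$ is the limit coefficient of $w_n=K^{h^-}_{0,n}\delta_r$.

To evaluate this for large $r$ we need the growth of $\varphi$. The function $J=\xi G'+(\xi^2-1)G$ vanishes at $+\infty$, and $J'=2\xi G^2$ by \eqref{eq:ode}. Hence $|J(\xi)|\le2G(\xi)\int_\xi^\infty yG(y)\,dy$ for $\xi>0$. The logarithmic derivative of $Ge^{\xi^2/2}/\xi$ is $J/(\xi G)$, which is thus integrable at $+\infty$. So $Ge^{\xi^2/2}/\xi$ has a positive finite limit. By \eqref{eq:ode2}, $\varphi$ is increasing, and $\varphi(\xi)\sim\Theta'\xi^2$ at $+\infty$ for a universal $\Theta'>0$.

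Let $m=[r^{2-\delta}]$. By \eqref{eq:rate},
\[
|c_\infty(r)-c_m|\le Cm^{1-\delta}(r/\sqrt m)^3=o(r^2),
\]
while
\[
c_m=\frac1\eta E\Big(m\,\varphi^{(m)}(S_m)\prod_{j<m}(1-V_j(S_j))\;\Big|\;S_0=r\Big).
\]
As $r\to\infty$, we have $S_m/r\to1$ in $L^2$, and the walk stays above $r/2$ with probability tending to $1$. Furthermore $\sum_{j<m}\sup_{x\ge r/2}V_j(x)\to0$. Indeed, each term tends to $0$, and for $j\ge1$ it is at most $2j^{-1}G(r/(2\eta\sqrt m))+Cj^{-1-\delta}$. Therefore $c_m\sim\Theta'r^2/\eta^3$. This proves (d), with $\Theta=\frac12\Theta'\int\psi$.

\subsection{Invariance}

Apply \eqref{eq:expansion} at $x=0$ to the front data $\one_{(-\infty,0]}$ and $\frac12\one_{(-\infty,0]}$, and subtract. The logarithmic terms cancel, and with \eqref{eq:q} we find that
\[
\sum_{r\ge0}E\big(2^{-\sum_{k\le r}Z_n^*(k)};\,M_n=r\big)=O(n^{-3/2}).
\]
By \eqref{eq:llt}, part (a) and Fatou's lemma, $\sum_rE\,2^{-\sum_{k\le r}Z^*(k)}<\infty$. Hence $Z^*$ has infinitely many particles almost surely.

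Now place the tip at $0$ and run one generation from $Z_n^*$ or from $Z^*$. Let $R\ge2\ell$. By \eqref{eq:cubic}, which also holds for $Z^*$, and the fourth moment assumption, the expected number of particles that jump from $(-\infty,-R)$ into $[-\ell,\infty)$ is at most
\[
C\sum_{j\ge0}(2^jR)^3(2^jR)^{-4}\le C/R .
\]
So for each $\ell$ the offspring of $Z_n^*$ in $[-\ell,\infty)$ converge in law, as finite configurations, to those of $Z^*$. Since $Z^*$ is infinite, it has offspring almost surely. Recentering at the rightmost offspring therefore commutes with the limit. Before the limit, recentering produces $Z_{n+1}^*$, except on an event of conditional probability $1-q_{n+1}/q_n\to0$. This proves (c). \qed

\section{Islands: Proof of Theorem \ref{thm:islands}}

In this section $V=2F$, $\lambda=\lambda_0$ and $\psi=\psi_0$.

\subsection{Sites with few particles}

For $0\le s<1$,
\[
\sum_{j\ge1}s^jP\{Z_n(x)=j\}=u_n[\delta_0](x)-u_n[(1-s)\delta_0](x).
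\]
By Corollary~\ref{cor:use} this equals $n^{-1/2-\lambda}(c(s)\psi^{(n)}(x)+o(1))$, uniformly in $x$. If power series with nonnegative coefficients converge to a finite limit on $[0,1)$, then their coefficients converge to those of the limit. Taking $x=0$ shows that $c(s)=\sum_j\gamma_js^j$. Taking arbitrary sequences $x_n$ along which $\psi^{(n)}(x_n)$ converges gives the uniform statement in (a).

Suppose that $g=P\{Z_m(\cdot)=j\}$ is not identically zero for some $m\ge1$. By \eqref{eq:deriv}, $K^{\delta_0}_{m,n}g(x)$ is the probability that $Z_n(x)=j$ and that these $j$ particles have a common ancestor in generation $n-m$. Proposition~\ref{prop:linear}(c) then shows that $\gamma_j>0$.

\subsection{A two-point estimate}

Write $I_n=\sum_xB_x$, where $B_x=\one\{Z_n(x)>0,\ Z_n(x+1)=0\}$. For $s\in[0,1]$ let
\[
h_s=\delta_{-1}+s\delta_0,\qquad u_j^s=u_j[h_s],\qquad w_j^s=\partial_su_j^s=K^{h_s}_{0,j}\delta_0 .
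\]
Abbreviate $K=K^{h_0}$ and $w_j=w_j^0$. Since $Q'$ is decreasing, $w_j^s\le w_j$. By \eqref{eq:bound},
\begin{equation}\label{eq:w}
\sup_xw_j(x)\le Cj^{-1/2-\lambda},\qquad\sum_xw_j(x)\le Cj^{-\lambda}\qquad(j\geq 1).
\end{equation}
Observe that $B_x=-\int_0^1\partial_s\prod_i(1-h_s(x-X_{n,i}))\,ds$. In particular, $EB_x\le w_n(x)$.

For $|d|\ge2$ let $v_j=u_j[h_s+h_t(\cdot-d)]$ and $z_j=-\partial_s\partial_tv_j$. Then
\[
EB_xB_{x-d}=\int_0^1\!\!\int_0^1z_n(x)\,ds\,dt .
\]
Differentiating \eqref{eq:conv} gives
\[
z_0=0,\qquad z_{j+1}=a*\big(Q'(v_j)z_j+|Q''(v_j)|\,\partial_sv_j\,\partial_tv_j\big).
\]
Because $v_j\ge\max(u_j^s,u_j^t(\cdot-d))$, we have $\partial_sv_j\le w_j^s$ and $\partial_tv_j\le w_j^t(\cdot-d)$, and also $Q'(v_j)\le Q'(u_j^0)$. The source term vanishes for $j=0$, and for $j\ge1$ we have $Q'(u^0_j)\ge Q'(1-p_0)>0$. Hence, for $k\le n$,
\begin{equation}\label{eq:z}
0\le K_{k,n}z_k\le C\sum_{j=1}^{k-1}K_{j,n}\big(w_j\,w_j(\cdot-d)\big).
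\end{equation}
Take $k=n$ and sum over $2\le|d|\le\ell$, using \eqref{eq:w} and $K_{j,n}w_j=w_n$. Since $B_x^2=B_x$ and $B_xB_{x\pm1}=0$, we obtain, for $\ell\ge1$,
\begin{equation}\label{eq:near}
\sum_x\sum_{|d|\le\ell}EB_xB_{x-d}\le Cn^{-\lambda}\sum_{j\ge1}\min\big(j^{-\lambda},\ell j^{-1/2-\lambda}\big)\le Cn^{-\lambda}\ell^{2-2\lambda}.
\end{equation}
The last step uses both inequalities $\frac12<\lambda<1$.

\subsection{Concentration}

Fix $\eps\in(0,\frac12)$ and let $k=n-[(1-\eps)n]$. Let $X_1,\dots,X_N$ be the positions in generation $n-k$. The conditional expectation of $B_x$ given that generation is
\[
b_x=\int_0^1\sum_iw_k^s(x-X_i)\prod_{l\ne i}\big(1-u_k^s(x-X_l)\big)\,ds .
\]
Put $\Lambda=\sum_xb_x$.

\begin{lem}\label{lem:conc}
$\displaystyle\lim_{\eps\to0}\limsup_{n\to\infty}n^{2\lambda-1}E(I_n-\Lambda)^2=0$.
\end{lem}

\begin{proof}
We have $E(I_n-\Lambda)^2=\sum_{x,d}(EB_xB_{x-d}-Eb_xb_{x-d})$. Let $\ell=\eps^{1/4}\sqrt n$. By \eqref{eq:near}, the terms with $|d|\le\ell$ contribute at most $C\eps^{(1-\lambda)/2}n^{1-2\lambda}$.

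For $|d|>\ell$, differentiate the identity $1-v_n(x)=E\prod_l(1-v_k(x-X_l))$ in $s$ and $t$. With \eqref{eq:deriv}, this gives
\[
z_n(x)\le K_{k,n}z_k(x)+E\sum_{i\ne i'}w_k^s(x-X_i)\,w_k^t(x-d-X_{i'})\prod_{l\ne i,i'}\big(1-v_k(x-X_l)\big).
\]
By \eqref{eq:z} and \eqref{eq:w}, the sum of the first term over all $x$ and $d$ is at most $Cn^{-\lambda}k^{1-\lambda}\le C\eps^{1-\lambda}n^{1-2\lambda}$.

For the second term, set $\zeta=\sup_{|y|\ge\ell/2}u_k^1(y)$. For each $y$, one of the numbers $u_k^s(y)$ and $u_k^t(y-d)$ is at most $\zeta$, while $v_k(y)$ is at least as large as both. Hence
\[
1-v_k(y)\le(1-u_k^s(y))(1-u_k^t(y-d))+\zeta .
\]
The product over $l\ne i,i'$ is therefore at most
\[
\prod_{l}\big(1-u_k^s(x-X_l)\big)\big(1-u_k^t(x-d-X_l)\big)+N\zeta+4q_k.
\]
After integration in $s$ and $t$, the first of these three summands contributes at most $Eb_xb_{x-d}$. Summed over $x$ and $d$, the other two contribute at most
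\[
Ck^{-2\lambda}(\zeta EN^3+q_kEN^2)\le Ck^{-2\lambda}(\zeta n^2+n/k).
\]
Proposition~\ref{prop:first} and the Gaussian decay of $F$ give $\zeta\le Ck^{-1}(e^{-c/\sqrt\eps}+o(1))$. So the last bound is at most $Cn^{1-2\lambda}(\eps^{-1-2\lambda}e^{-c/\sqrt\eps}+o(1))$.
\end{proof}

\subsection{The limit law}

For a finite measure $\mu$ define
\[
\mathcal I_\eps(\mu)=\eps^{-1/2-\lambda}\int\Big\langle\mu,\psi\Big(\frac{\xi-\cdot}{\sqrt\eps}\Big)\Big\rangle\exp\Big\{-\frac2\eps\Big\langle\mu,F\Big(\frac{\xi-\cdot}{\sqrt\eps}\Big)\Big\rangle\Big\}\,d\xi .
\]
This functional is weakly continuous. Let $\mu_n$ be the measure in \eqref{eq:dw} for $t=1-\eps$. By telescoping,
\[
b_x=\sum_i(u_k^1-u_k^0)(x-X_i)\prod_{l<i}\big(1-u_k^1(x-X_l)\big)\prod_{l>i}\big(1-u_k^0(x-X_l)\big).
\]
Suppose that $N\le Cn$. By Proposition~\ref{prop:first}, the product over $l\neq i$ differs by $o(1)$, uniformly, from the exponential in $\mathcal I_\eps(\mu_n)$ at $\xi=x/(\eta\sqrt n)$. By Proposition~\ref{prop:linear}(b),(c), there is $c_*>0$ such that
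\[
\|k^{1/2+\lambda}(u_k^1-u_k^0)-c_*\psi^{(k)}\|_k\to0 .
\]
Summing over $x$ and replacing the Riemann sum by an integral gives
\[
n^{\lambda-1}\Lambda=c_*\sigma^2\eta\,\mathcal I_\eps(\mu_n)+o(1),
\]
uniformly on $\{N\le Cn\}$.

Let $g$ be bounded and Lipschitz, with $g(0)=0$. By \eqref{eq:dw} and \eqref{eq:q},
\[
\sigma^2n\,Eg(n^{\lambda-1}\Lambda)\to\N\big[g\big(c_*\sigma^2\eta\,\mathcal I_\eps(Y_{1-\eps})\big)\big].
\]
Both $I_n$ and $\Lambda$ vanish unless $N>0$, an event of probability $O(1/n)$. The Cauchy--Schwarz inequality therefore gives
\[
n\,E\big|g(n^{\lambda-1}I_n)-g(n^{\lambda-1}\Lambda)\big|\le C\big(n^{2\lambda-1}E(I_n-\Lambda)^2\big)^{1/2},
\]
which Lemma~\ref{lem:conc} makes small.

It remains to let $\eps\to0$. The first moment formula of \cite{hughes} states that, for super-Brownian motion started from $\mu$, the expected total boundary local time at time $\eps$ is $C_*\mathcal I_\eps(\mu)$, for a universal $C_*>0$. By the Markov property, $C_*\mathcal I_\eps(Y_{1-\eps})$ is the conditional expectation of $L$ given $(Y_t)_{t\le1-\eps}$. Since $Y$ has continuous paths, the martingale convergence theorem, applied on the event $\{Y_{1/2}\ne0\}$ of finite measure, shows that it converges to $L$ in $L^1(\N)$. Hence
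\[
\sigma^2n\,Eg(n^{\lambda-1}I_n)\to\N[g(\gamma L)],\qquad\gamma=c_*\sigma^2\eta/C_* .
\]
Dividing by $\sigma^2nq_n\to2=\N(Y_1\ne0)$ proves part (b). \qed

\end{document}
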